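\documentclass[12pt,reqno]{amsart}
\usepackage{amsfonts,amssymb}

\newcommand{\F}{{\mathbb F}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\KK}{{\mathbb K}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\ft}{{\mathfrak t}}
\newcommand{\bm}{{\mathbf m}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\End}{\operatorname{End}}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{On planar functions in large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be an odd prime and $q=p^n$. The Dembowski--Ostrom conjecture predicts that every planar function on $\F_q$ is quadratic. It is false for $p=3$, and for arbitrary planar functions it has been established only when $n=1$. We prove that, for every $n$, it holds for all but finitely many primes $p$. No assumption is made on the degree, the shape or the symmetries of the function.
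\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be an odd prime and $q=p^n$. A function $f:\F_q\to\F_q$ is {\it planar} if $x\mapsto f(x+a)-f(x)$ is a bijection for every $a\ne0$. We say that $f$ is {\it quadratic} if
\[
f(x)=\sum_{0\le i\le j<n}a_{ij}x^{p^i+p^j}+\sum_{0\le i<n}b_ix^{p^i}+c,
\]
that is, if its coordinates over $\F_p$ are polynomials of degree at most two. Up to equivalence, these are the functions of DO type.

Dembowski and Ostrom \cite{DO} introduced planar functions to describe planes of order $q$ with a collineation group of order $q^2$. Quadratic planar functions correspond to commutative semifields of odd order \cite{CH}, and the Dembowski--Ostrom conjecture says that there are no other planar functions. Coulter and Matthews \cite{CM} found counterexamples in characteristic three. None is known for $p\ge5$.

The case $n=1$ was settled by Gluck \cite{Gl}, Hiramine \cite{Hi}, and R\'onyai and Sz\H{o}nyi \cite{RS}. For $n\ge2$ the results in the literature concern functions of a special form. Planar monomials are classified for $n=2,3,4$ in \cite{C,BCV,CL}, and for $n$ a power of two and $p>5$ in \cite{BB}. Monomials and polynomials whose degree is small compared with $q$ are studied in \cite{Z,CSZ}. Feng \cite{Feng} proved that a homogeneous planar function over $\F_{p^2}$ is equivalent to $x^2$, by attaching ovals to its character sums. In this paper we treat arbitrary planar functions, in every degree $n$.

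\begin{thm}\label{thm_main}
For every positive integer $n$ there is a number $p_0(n)$ such that, for all primes $p>p_0(n)$, every planar function on $\F_{p^n}$ is quadratic.
\end{thm}

In particular, for $p>p_0(n)$ the plane defined by a planar function on $\F_{p^n}$ is a commutative semifield plane. Our proof gives no explicit value of $p_0(n)$, and it does not decide the conjecture for fixed $p\ge5$ and growing $n$.

Like the proofs in \cite{RS,Feng}, ours starts from character sums and ends with an oval. In Section 3 we show that the graph of $f$ lies on an $n$-dimensional variety $Y$ of bounded degree. In Section 4 we determine exactly which rational points of $Y$ belong to the graph, and how $Y$ behaves at infinity. In Section 5 we show that the Hessian of $f$ at a general point is the multiplication of a commutative presemifield, which over the algebraic closure does not depend on the point. In Section 6 we degenerate $Y$ to an oval in a translation plane, and in Section 7 we deduce that the Hessian is constant.

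\section{Preliminaries}

We regard a planar function as a map $f:V\to N$ between two copies of $\F_p^n$. Put $G=V\oplus N$, and let $D\subset G$ be the graph of $f$. Let $\eta$ be the Legendre symbol, $\omega=\exp(2\pi\sqrt{-1}/p)$ and $g=\sum_t\omega^{t^2}$. For a function $m$ on $G$ and $\chi\in G^*$, put $\hat m(\chi)=\sum_zm(z)\omega^{\chi(z)}$. We write $\|\cdot\|$ for the $\ell^2$-norm and $[z]$ for the coordinatewise Teichm\"uller lift of $z$. Part (5) of the next lemma uses Stickelberger's theorem in the same way as \cite{Hou,BB}.

\begin{lemma}\label{lem_basic}
The following hold.
\begin{enumerate}
\item Every element of $G\setminus N$ is $d-d'$ for exactly one pair $(d,d')\in D^2$, and no nonzero element of $N$ has this form.
\item For $\chi\notin N^\perp$ there are $\epsilon(\chi)=\pm1$ and $\varphi(\chi)\in\F_p$ such that
\[
\hat1_D(t\chi)=\eta(t)^n\epsilon(\chi)g^n\omega^{t\varphi(\chi)}\quad\text{for all }t\in\F_p^*.
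\]
Moreover $\hat1_D$ vanishes on $N^\perp\setminus\{0\}$.
\item Define $X$ by $\hat X=g^{2n}\omega^\varphi$ off $N^\perp$ and $\hat X=0$ on $N^\perp$. Then $X=0$ on $D$ and $X=\pm1$ off $D$. For $s\ne0,1$ and $z\in G$,
\begin{equation}\label{eqn_sec}
\#\{(d,d')\in D^2: sd+(1-s)d'=z\}=1+\eta(s(1-s))^nX(z).
\end{equation}
In particular, no three points of $D$ are collinear.
\item If $m$ is real, is supported on $D$ and has sum zero, then
\[
\sum_{\chi\notin N^\perp}\Big|\sum_{t\ne0}\eta(t)^n\hat m(t\chi)\omega^{-t\varphi(\chi)}\Big|^2\le pq^2\|m\|^2.
\]
\item For every polynomial $\Phi$ over $\Z_p$, the $p$-adic valuation of $\sum_{d\in D}\Phi([d])$ is at least $n/2-\deg\Phi/(p-1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) restates planarity. It gives $|\hat1_D(\chi)|^2=q$ off $N^\perp$. Since $p$ is totally ramified in $\Q(\omega)$, Kronecker's theorem shows that $\hat1_D(\chi)/g^n$ is a root of unity. Galois conjugation now gives (2).

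By (2), the two sides of \eqref{eqn_sec} have the same Fourier transform. Taking $s=1/2$, we see that $X$ is an odd integer off $D$. Since $\|X\|^2=q^2-q$, part (3) follows.

In (4), expand the square as a sum over $s,t\ne0$. The terms with $s=t$ contribute at most $pq^2\|m\|^2$. For $s\ne t$, the coefficient of $m(d)m(d')$ is
\[
q\,\eta(-st)^nX\big((sd-td')/(s-t)\big).
\]
By (3) this is $q$ if $d\ne d'$ and $0$ if $d=d'$. So each such term equals $-q\|m\|^2\le0$.

Finally, on $\F_p$ the function $z\mapsto[z]$ equals $\sum_{t\ne0}[t]^{-1}\omega^{tz}$ divided by a Gauss sum of valuation $1/(p-1)$. All character sums of $D$ have valuation at least $n/2$, and (5) follows.
\end{proof}

From now on {\bf we fix $n$ and assume that Theorem \ref{thm_main} fails for $n$}. Choose a nonquadratic planar function for each of infinitely many primes, and a nonprincipal ultrafilter on this set of primes. All assertions, and the symbols $O$, $o$, $\gg$ and $\asymp$, refer to this ultrafilter. ``Almost all'' means all but a proportion $o(1)$, and ``general'' means outside a proper subvariety of bounded degree.

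The ultraproduct $k$ of the fields $\F_p$ is a pseudofinite field of characteristic zero. We identify varieties over $k$ with families of varieties of bounded degree over $\F_p$. The field $K=\bigcup_jk((t^{1/j}))$ has the same absolute Galois group as $k$, and we call its points {\it arcs}. We use the following standard facts; for the first three see \cite{CDM}.

\begin{itemize}
\item[(A)] A geometrically irreducible variety of dimension $e$ has $(1+o(1))p^e$ rational points. The Zariski closure of a definable set of $k$-points has geometrically irreducible components. If this closure has dimension $e$, then the set has size $\asymp p^e$, uniformly in families.
\item[(B)] A system of polynomial equations and inequations over $k$ that is solvable in a regular extension of $k$ is solvable in $k$.
\item[(C)] Consider finitely many generically finite covers of a geometrically irreducible variety. Suppose that a relation between the numbers of rational points in their fibres holds over almost all $k$-points. By Chebotarev's theorem it holds for the numbers of fixed points of every element of the Frobenius coset in the monodromy group. Hence it holds over all $k$-points and all arcs of a dense open set.
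\item[(D)] The conormal variety of an irreducible $Z\subsetneq G$ consists of the pairs $(z,\chi)$ with $z$ smooth and $\chi(T_zZ)=0$. It dominates $G^*$ if and only if the Hessian $\Hess_z(\chi|_Z)$ is generically nondegenerate. We then call $Z$ {\it nondefective}. By biduality, in this case $(z,\chi)\mapsto(\chi,\chi(z))$ is birational onto a hypersurface $Z^\vee$, which determines $Z$. Otherwise the components of the general fibres of $(z,\chi)\mapsto\chi$ are open subsets of affine spaces of positive dimension, called {\it contact spaces}.
\end{itemize}

\section{The variety}

For an ideal $\fb$, let $h_\fb(j)$ be the dimension of the space of polynomials of degree at most $j$ modulo $\fb$. We write $h_Y$ when $\fb$ is the ideal of a variety $Y$. The following bound is due to Chardin and Philippon \cite{CP}.

\begin{lemma}\label{lem_hilb}
Let $\fa\subset\overline\F_p[z_1,\dots,z_m]$ be generated in degree at most $r$. Let $\fb\supset\fa$ be unmixed of dimension $e$, with minimal primes that are minimal over $\fa$. Then $h_\fb(j)\ge\deg(\fb)\binom{j-mr+e}{e}$ for $j\ge mr$.
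\end{lemma}

\begin{proof}
If $\fb'$ is the top-dimensional part of a general hyperplane section, then $h_\fb(j)-h_\fb(j-1)\ge h_{\fb'}(j)$. So we may assume $e=0$. Take general combinations $H_1,\dots,H_m$ of the generators of $\fa$, and let $\mathcal O$ be the product of the local rings of their zero scheme at the zeros of $\fb$. Write $H_i(z)-H_i(z')=\sum_jH_{ij}(z,z')(z_j-z_j')$. The tensor $\det(H_{ij})$ induces an isomorphism from the dual of $\mathcal O$ to $\mathcal O$, by \cite{SS}. Its degree in $z$ is less than $mr$, so the polynomials of degree at most $mr$ map onto $\mathcal O$.
\end{proof}

The next lemma concerns arbitrary sets. Its third step is a form of the method of Stepanov and of St\"ohr and Voloch \cite{SV}.

\begin{lemma}\label{lem_piece}
Fix $m$ and $\kappa>0$, and let $S\subset\F_p^m$ be nonempty. There are a polynomial $A$ over $\F_p$ of degree at most $\kappa p$ and a geometrically irreducible variety $Y$ over $\F_p$ of bounded degree such that $\{z\in S:A(z)\ne0\}$ lies in $Y$ and has $\gg p^{\dim Y}$ elements.
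\end{lemma}

\begin{proof}
Let $I(j)$ be the space of polynomials of degree at most $j$ vanishing on $S$. Choose $r_0<\dots<r_{m+1}$, with each $r_i/p$ a positive constant that is sufficiently small in terms of $r_{i+1}/p$, and with $r_{m+1}/p$ sufficiently small in terms of $\kappa$.

{\it Step 1: tangent spaces.} Start with $i=\rho=0$ and $J=1$. Suppose that the gradients of the members of $I(r_{i+1})$ have rank greater than $\rho$ at some point of $S$. Then replace $\rho$ by this rank, and choose $H_1,\dots,H_\rho\in I(r_{i+1})$ with a Jacobian minor $J$ that is nonzero at that point. Replace $S$ by $S\cap\{J\ne0\}$ and $i$ by $i+1$. This happens at most $m$ times, and the minors used will be factors of $A$.

At the end put $r=r_i$, $l=r_{i+1}$ and $e=m-\rho$. Then $S$ lies on the smooth $e$-dimensional variety $Y'=\{H_1=\dots=H_\rho=0,\ J\ne0\}$. The coordinates $x_1,\dots,x_e$ not used in $J$ are local coordinates on $Y'$. The derivation $\theta_i=J\,\partial/\partial x_i$ sends a polynomial to a Jacobian minor of order $\rho+1$. So it raises degrees by at most $mr$, and it sends $I(l)$ to polynomials vanishing on $S$.

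{\it Step 2: a component with many points.} Let $Z(j)$ be the zero set of $I(j)$. At each point of $S$, two consecutive sets among $Z(l/(4m)^i)$, $0\le i\le m+1$, have the same local dimension. After dividing $l$ by a power of $4m$, we therefore find $e_0$ with the following property. Let $Y_0$ be the union of the $e_0$-dimensional common components of $Z(l)$ and $Z(l/4m)$ that meet $S$. Then $Y_0$ contains at least $|S|/(m+1)^2$ points of $S$.

Let $\fb$ be the intersection of the primary components of the ideal generated by $I(l/2)$ that belong to the components of $Y_0$. Lemma \ref{lem_hilb} gives
\begin{equation}\label{eqn_deg}
\deg(\fb)\frac{(l/4)^{e_0}}{e_0!}\le h_\fb(l/2)\le|S|\le(m+1)^2\deg(Y_0)p^{e_0}.
\end{equation}
Put $\nu=\lfloor l/(2mr)\rfloor$. All $\theta$-derivatives of order at most $\nu$ of a member of $I(l/2)$ lie in $I(l)$, so they vanish on $Y_0$. If $e_0<e$, this forces $\deg\fb\ge\nu\deg Y_0$, which contradicts \eqref{eqn_deg} because $r/p$ is small. Thus $e_0=e$. By \eqref{eqn_deg}, some component $Y$ of $Y_0$, say of degree $\delta$, satisfies
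\begin{equation}\label{eqn_dense}
|S\cap Y|\ge\alpha\delta p^e,
\end{equation}
where $\alpha>0$ depends only on $m$ and $l/p$. Since $Y$ is a component of $\overline{Y'}$ through a smooth rational point, it is defined over $\F_p$.

{\it Step 3: the degree is bounded.} Choose $j$ large in terms of $\alpha$, and suppose that $\delta>j$. Then $0<e<m$. We may assume that $r/p$ is small in terms of $j$. By B\'ezout's theorem, the multiplicities of an effective $(e-1)$-cycle of degree $\delta'$ at the points of $\F_p^m$ have sum at most $\delta'p^{e-1}$. So a divisor of degree $O_j(\delta r)$ on $Y$ cannot contain $S\cap Y$.

Let $\bm$ be a vector of monomials forming a basis of the polynomials of degree at most $j$ on $Y$. A general projection of $Y$ to a hypersurface shows that its length $M$ is at least $\binom{j+e+1}{e+1}$. Let $\mu$ be maximal with $\binom{\mu+e}{e}<M$, so that $\mu\gg j^{1+1/e}$. Let $O_i$ be the span over $\F_p(Y)$ of the derivatives $\partial^\gamma\bm$ with $|\gamma|\le i$. Then $\dim O_\mu<M$.

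Suppose that $O_\mu=O_{\mu+1}$. Then the reduced echelon basis of $O_\mu$ has zero derivatives, so its entries are $p$-th powers. They are not all constant, because the entries of $\bm$ are linearly independent. Hence there is a nonconstant $\beta\in\F_p(Y)$ such that $\beta^p$ is a quotient of polynomials of degree $O_j(r)$. The zero and pole divisors of $\beta^p-\beta$ have degree $O_j(\delta r)$, and together they contain $S\cap Y$. This is impossible.

So there is a vector $\mathbf a$ of polynomials of degree $O_j(r)$ that is orthogonal to $O_\mu$ but not to $O_{\mu+1}$. By the Leibniz rule, $\partial^\gamma\mathbf a\cdot\bm$ vanishes on $Y$ for all $|\gamma|\le\mu$, but not for some $|\gamma|=\mu+1$. The latter function is nonzero at some point of $S\cap Y$. Put $\Phi=\sum_ia_i\bm_i^p$. At rational points, $\partial^\gamma\Phi=\partial^\gamma\mathbf a\cdot\bm$. Therefore $\Phi$ is nonzero on $Y$ and vanishes to order greater than $\mu$ on $S\cap Y$. With \eqref{eqn_dense} this gives
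\[
\mu\alpha\delta p^e\le\delta\,(jp+O_j(r))\,p^{e-1},
\]
which is false for large $j$. Hence $\delta\le j$.

{\it Step 4: separating $Y$.} Since $\delta$ is bounded, there are polynomials $c,H_1',\dots,H_\rho'$ of bounded degree such that $c$ does not vanish on $Y$, the $H_i'$ do, and $c$ multiplies the ideal of $Y$ into $(H_1',\dots,H_\rho')$. Write $cH_i=\sum_jA_{ij}H_j'$ with $\deg A_{ij}\le r+O(1)$. By Cramer's rule, $c\det(A_{ij})$ vanishes on $S\setminus Y$. Comparing gradients shows that it is nonzero at the points of $S\cap Y$ where $c\ne0$. We take for $A$ its product with the minors from Step 1.
\end{proof}

\begin{lemma}\label{lem_cover}
The set $D$ lies in a union of boundedly many geometrically irreducible, nondefective varieties $Y_i$ over $\F_p$, of dimension $n$ and bounded degree, with $|D\cap Y_i|\gg q$.
\end{lemma}

\begin{proof}
Suppose that the varieties found so far do not cover $D$. Take a polynomial of bounded degree that vanishes on them but not on $D$, and apply Lemma \ref{lem_piece} to the part of $D$ where it is nonzero. We obtain a new variety $Y$, of dimension $e\le n$, and a polynomial $A$ of degree at most $p/(6n+6)$, such that $\{d\in D:A(d)\ne0\}$ lies in $Y$ and has $\gg p^e$ points. If $Y$ were defective, then $D$ would have positive density in some contact space and would contain three collinear points. So $Y$ is nondefective.

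It remains to show that $e=n$. The constants in Lemma \ref{lem_piece} are uniform, so the process will then stop after boundedly many steps. Suppose that $e<n$.

Choose a smooth geometric point $y_0$ of $Y$ and a polynomial $H$ over $\Z_p$ of bounded degree, such that $H$ vanishes on $Y$ modulo $p$ and the covector $dH(y_0)$ has nondegenerate Hessian. Put
\[
c=\big(H(z_1^p,\dots,z_{2n}^p)-H(z)^p\big)/p.
\]
Then $H([d])/p\equiv c(d)\pmod p$ for $d\in Y(\F_p)$. Give the function $z^\gamma c^\beta$ the {\it weight} $|\gamma|+p\beta$, and put $E=e(p-1)/2$. Lemma \ref{lem_basic}(5), applied to a lift of $A^{n+1}A'z^\gamma$ times $H^\beta$, shows that
\begin{equation}\label{eqn_orth}
\sum_{d\in D}(A^{n+1}A'z^\gamma c^\beta)(d)=0\quad\text{in }\F_p
\end{equation}
whenever $\deg A'\le p/5$ and the weight is at most $E+O(1)$. This is absurd if $e=0$, so let $e\ge1$.

Let $\cV\subset\F_p[Y]$ be the span of the functions of weight at most $E$. We claim that $\cV$ spans $\F_p(Y)$ over $\F_p(Y)^p$. By Nakayama's lemma it suffices to show that $\cV$ spans $T=\overline\F_p[x]/(x_1^p,\dots,x_e^p)$, where the $x_i$ are affine functions forming local coordinates at $y_0$.

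Write $z=y_0+\zeta$ and $\ell=dH(y_0)(\zeta)$. We can choose the $x_i$ so that $\ell=Q+\cdots$ on $Y$, with $Q=\sum x_i^2/2$. Lift $y_0$ and the series $\zeta(x)$ modulo $p^2$, keeping $H=0$ and $\zeta(0)=0$, and compute modulo $(p^2,x_1^p,\dots,x_e^p)$. Each $\zeta_i^p$ is then divisible by $p$. Also $z_i^p-y_{0i}^p-\zeta_i^p$ is $p$ times a polynomial of degree less than $p$. Taylor expansion of $H(z_1^p,\dots,z_{2n}^p)$ therefore gives, in $T$,
\[
c=\ell^p/p+(\text{a polynomial in $z$ of degree at most $p$}).
\]
Now $\ell^p/p$ equals $Q^p/p$ plus terms of higher order. Writing $j=j_0+pj_1$ with $j_0<p$, we conclude that the span of $\cV$ contains $x^\gamma Q^j/j!$ plus terms of higher order, whenever $|\gamma|+j\le E$.

These leading terms span $T$. Indeed, under $x^2/2$ and $-\partial^2/2$, the space $\overline\F_p[x]/(x^p)$ is a sum of two restricted simple $\mathfrak{sl}_2$-modules. So $T$ is a rational $\mathrm{SL}_2$-module. The divided powers of the raising operator are the $Q^j/j!$, and the forms of degree $E+\lambda$ make up the $\lambda$-weight space. The Weyl element maps the forms of degree $E-\lambda$ onto those of degree $E+\lambda$. By the Poincar\'e--Birkhoff--Witt theorem, for $\lambda>0$ each of the latter is thus a sum of products of $Q^{\lambda+i}/(\lambda+i)!$ with forms of degree $E-\lambda-2i$, $i\ge0$. This proves the claim.

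We now pass to rational points. Choose coordinates that are \'etale on an open set $U\subset Y$ of bounded complexity. Let $\theta_i$ be the coordinate derivations multiplied by a common denominator. After multiplying $A$ by a polynomial of bounded degree, we may assume that $A$ vanishes on $Y\setminus U$. Fix a large integer $j$, and choose a basis $v_1,\dots,v_{p^e}\in\cV$ of $\F_p(Y)$ over $\F_p(Y)^p$. The functions $\sum v_ia_i^p$ with $\deg a_i\le j$ form a space of dimension $p^eh_Y(j)$. It has codimension $O(p^ej^{e-1})$ among the polynomials of degree at most $pj+O(p)$ on $Y$, with constants independent of $j$. The polynomials of degree at most $pj$ realize arbitrary jets of order less than $j-2n$ at all points of $U(\F_p)$ simultaneously.

On $Y$ we have $dc=\sum_i(\partial H/\partial z_i)^pz_i^{p-1}dz_i$, and $a^p=a$ at rational points. So each of the $\gg j^e$ components $\theta^\gamma(\sum v_ia_i^p)$ of the jet lies in the space $\cV^+$ of functions on $U(\F_p)$ spanned by those of weight at most $E+O(j)$. It follows that $\cV^+$ has codimension $O(p^e/j)$. But by \eqref{eqn_orth} it is orthogonal to the functions $A^{n+1}A'1_D$. These span a space of dimension $\gg p^e$, because a polynomial whose degree is a small constant times $p$ cannot vanish on their support without vanishing on $Y$. For large $j$ this is a contradiction.
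\end{proof}

To see that there is only one $Y_i$, we use $\ell$-adic sheaves. Write $u\approx u'$ if $\|u-u'\|=o(\|u\|)$. An {\it irreducible function} is the trace function of a geometrically irreducible perverse sheaf, pure of weight zero and of bounded complexity. Its {\it support} is that of the sheaf. We need the following facts from \cite{De,BBD,La,QST}. An irreducible function with support $Z$ has norm $1+o(1)$, and norm $o(1)$ on each proper subvariety of $Z$ of bounded degree. Outside one such subvariety it comes from a lisse sheaf and is $O(p^{-\dim Z/2})$. In particular it has norm $o(1)$ on any set of size $o(p^{\dim Z})$. The unitary Fourier transform preserves irreducible functions, and bounded complexity is preserved by the six operations and by passing to constituents.

For a function $m$ on $G$, define $m^\sharp$ on $\F_p\times G$ by $m^\sharp(t,tz)=\eta(t)^nm(z)$ for $t\ne0$, and $m^\sharp=0$ for $t=0$. Its unitary Fourier transform is
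\[
\cF m^\sharp(\chi,c)=p^{-n-1/2}\sum_{t\ne0}\eta(t)^n\hat m(t\chi)\omega^{-tc}.
\]
Put $w=1_D^\sharp$ and $\Gamma=\{(\chi,\varphi(\chi)):\chi\notin N^\perp\}$. Lemma \ref{lem_basic}(2) gives
\begin{equation}\label{eqn_Fw}
\cF w\approx p^{1/2-n}g^n\,\epsilon\,1_\Gamma.
\end{equation}

\begin{lemma}\label{lem_phase}
Let $m$ be an irreducible function with support $Y_i$. Then $p^{-1/2}\cF m^\sharp\approx m'$ for an irreducible function $m'$, whose support is either the whole space or $Y_i^\vee$. In the second case, if the sheaf of $m$ is generically constant, then $m'(\chi,\chi(y))$ is a constant multiple of $\eta(\det\Hess_y(\chi|_{Y_i}))$ for general conormal pairs $(y,\chi)$.
\end{lemma}

\begin{proof}
Let $\cM$ be the sheaf of $m$. Take the middle extension across $t=0$ of the sheaf corresponding to $m^\sharp$, and let $\cM'$ be its Fourier transform. This gives $m'$.

Let $s$ be an extra variable if $n$ is odd, and let $s=0$ if $n$ is even. Put $u(\chi,y,s)=(\chi,\chi(y)+s^2)$. Since $\sum_{s\in\F_p}\omega^{ts^2}=g\eta(t)$ for $t\neq0$, the complexes $\cM'$ and $Ru_!\cM$ agree, up to shift and twist, modulo complexes that are constant in $c$. So they have the same vanishing cycles in the variable $c$.

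Let $(\chi,c)$ be the generic point of $Y_i^\vee$, and let $y$ be its point of contact. At $(y,0)$ the function $\chi+s^2$ has an ordinary quadratic critical point in an even number of variables. Its vanishing cycles are a twist of $\cM_y$ tensored with the quadratic character of the discriminant \cite[XV]{SGA}. Since the point is isolated, they form a direct summand of the vanishing cycles of $Ru_!\cM$ at $c$. Hence the support of $\cM'$ contains $Y_i^\vee$. If the support is not the whole space, it equals $Y_i^\vee$. The summand is then the whole generic stalk of $\cM'$, by irreducibility.
\end{proof}

\begin{thm}\label{thm_var}
The set $D$ consists of almost all rational points of one geometrically irreducible, nondefective variety $Y$ of dimension $n$ and bounded degree. There is a constant $\epsilon_0=\pm1$ such that, for almost all conormal pairs $(y,\chi)$,
\begin{equation}\label{eqn_phase}
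\varphi(\chi)=\chi(y),\qquad\epsilon(\chi)=\epsilon_0\,\eta(\det\Hess_y(\chi|_Y)).
\end{equation}
\end{thm}

\begin{proof}
Put $\Sigma=Y_1^\vee(\F_p)$. We have $\la1_{Y_1}^\sharp,w\ra\gg pq$, and $\Gamma$ has density at most $1/p$. By \eqref{eqn_Fw}, the second case of Lemma \ref{lem_phase} holds for the constant function on $Y_1$, and $|\Gamma\cap\Sigma|=\gamma q^2$ with $\gamma\gg1$.

Put $\psi=\cF^{-1}1_\Sigma$. Then $\psi/q$ is approximately an irreducible function, and $\la\psi,\cF^{-1}1_\Gamma\ra=\gamma q^2$. Now $\cF^{-1}1_\Gamma$ equals $\pm p^{-1/2}X(z)$ at $(t,tz)$ for $t\ne0$, and has norm $o(q)$ on $t=0$. So the irreducible function has full support. Hence $\psi\approx\psi_0$, where $p^{1/2}\psi_0$ is the trace function of a lisse sheaf of weight zero on a dense open cone, extended by zero. Like $1_\Sigma$, the function $\psi_0$ is invariant under scalars.

Fix $i$, and write $|D\cap Y_i|=\alpha q$. Put $u=\cF^{-1}(1_\Sigma\cF w)=p^{-n-1/2}w*\psi$. Lemma \ref{lem_basic}(4), applied to $1_{D\cap Y_i}-\alpha1_D$, together with \eqref{eqn_Fw}, gives
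\[
\la1_{D\cap Y_i}^\sharp,u\ra=(\alpha\gamma+o(1))pq.
\]
So $u$ has norm $\gg\|w\|$ on the cone over $Y_i$. On this cone, replacing $\psi$ by $\psi_0$ changes $u$ by a function of norm $o(\|w\|)$. Indeed, $|\cF w|\le p^{(1-n)/2}$ for $\chi\ne0$, and the frequencies with $\chi=0$ contribute $o(1)$ pointwise by the Cauchy--Schwarz inequality. After this replacement, $u$ becomes $m_0^\sharp$ for $t\neq0$, where
\[
m_0=\frac1q\sum_{d\in D}\rho_d,\qquad\rho_d(z)=p^{-1/2}\sum_{s\ne0}\eta(s)^n\psi_0(1-s,z-sd).
\]

Since $\|m_0|_{Y_i}\|^2\gg q$, some $\rho_d|_{Y_i}$ has inner product $\gg q$ with $m_0$. By Deligne's theorem $\rho_d$ is, at general points of $Y_i$, the trace function of a lisse sheaf of weight zero and bounded complexity, up to an error $O(p^{-1/2})$. One of its constituents gives an irreducible function $m$ with support $Y_i$ and $|\la m^\sharp,u\ra|\gg\|m^\sharp\|\|w\|$. Thus a positive proportion of the norm of $\cF m^\sharp$ lies on $\Sigma$. Lemma \ref{lem_phase} gives $Y_i^\vee=Y_1^\vee$, so $Y_i=Y_1$.

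This proves the first assertion, by (A). Now $w\approx1_Y^\sharp$, and \eqref{eqn_phase} follows by comparing \eqref{eqn_Fw} with Lemma \ref{lem_phase}.
\end{proof}

\section{The points at infinity}

We now regard $Y$ as a variety over $k$. Let $x:Y\to V$ and $f:Y\to N$ be the two projections. Let $Y^\circ$ be a smooth dense open subset on which $x$ is \'etale; we shall shrink it when convenient.

A $k$-point of an irreducible variety is {\it central} if it lifts to a $k$-point of a resolution of singularities. Equivalently, it is the limit of an arc in any prescribed dense open subset. Let $Y^c$ be the set of central points of $Y$. Let $\overline Y$ be the projective closure of $Y$, and let $P\subset\overline Y\times\overline Y\times G$ be the closure of the graph of $(a,a')\mapsto a-a'$. The central points of $P$ with $a,a'\in Y$ correspond to the pairs in $Y^c\times Y^c$.

\begin{lemma}\label{lem_conn}
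Let $v\in G(k)$. Every arc of $G$ with limit $v$ lifts to an arc of $P$ with a central limit. If $P$ has more than one central point over $v$, then each of them lies on a curve over $v$ with infinitely many central points.
\end{lemma}

\begin{proof}
By Lemma \ref{lem_basic}(1) and (C), each element of the Frobenius coset for $P\to G$ has exactly one fixed point. In other words, this cover is exceptional in the sense of \cite{GTZ}. By flattening \cite{RG} and resolution, there is a sequence of blowups with smooth centres $G'\to G$ such that the normalization $P'$ of $G'$ in $k(P)$ maps to $P$. The number of rational points of $P'$ over a rational point of $G'$ is the average number of fixed points on a coset of the inertia group. So $P'\to G'$ is bijective on $k$-points and on arcs. Consequently the central points of $P$ are exactly the images of the $k$-points of $P'$, and the first assertion follows.

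Any two $k$-points of $G'$ over $v$ are joined by a chain of maps $\mathbb P^1_k\to G'$ over $v$, linked at $k$-points. This follows by induction on the number of blowups. The pullback of $P'$ to such a $\mathbb P^1$ has one rational point in every rational fibre. So it has a unique geometrically irreducible component dominating $\mathbb P^1$. By the argument above, the normalization of this component maps bijectively to $\mathbb P^1$ on $k$-points. The chain therefore lifts to a chain of geometrically irreducible curves in $P'$. Its image in $P$ gives the second assertion.
\end{proof}

\begin{thm}\label{thm_proper}
We have $D=Y^c$. For $v\in G(k)\setminus N$, the only central point of $P$ over $v$ is the one given by the pair in $D^2$ with difference $v$. If an arc of $Y^\circ$ has a pole, then its leading coefficient lies in $N$.
\end{thm}

\begin{proof}
Put $\Omega=Y^c\setminus D$ and $I=D\setminus Y^c$. Both sets have size $o(q)$. Let $M$ be the set of $v\notin N$ over which there is a central point other than the one given by $D^2$. Let $M_\infty\subset M\cup N$ be the definable set of $v$ over which there is a central point with $a$ or $a'$ at infinity.

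Let $v\in M$. If its pair in $D^2$ does not meet $I$, then by Lemma \ref{lem_conn} and (A) there are $\gg p$ pairs in $Y^c\times Y^c$ with difference $v$. All but one of these meet $\Omega$. Hence
\begin{equation}\label{eqn_M}
|M|\le2|I|q+O(|\Omega|q/p).
\end{equation}
On the other hand $\Omega-(D\setminus I)\subset M\cup N$, and distinct translates of $-D$ have at most one common point. So $|M|\ge(1-o(1))|\Omega|q$. It follows that $|\Omega|=O(|I|)$ and $|M|=O(|I|q)$.

We next show that $\overline{M_\infty}$ is ruled. Let $k'/k$ be a finitely generated regular extension. Let $a,a'\in Y^\circ(k'((t)))$, with $a=t^{-j}z+\cdots$, $j>0$, $z\neq0$, and suppose that $a-a'$ has a limit $v$. Let $Z$ be the closure over $k$ of the line through $z$. For $s\in k'$ and a derivation $\partial$ of $k'/k$, the automorphism $\exp(t^j(\partial+st\,\partial_t))$ sends $a$ to $a+\partial z-jsz+O(t)$. Pairing this new point with $a'$ and using (B), we obtain
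\begin{equation}\label{eqn_ruled}
v+T_zZ\subset\overline{M_\infty}.
\end{equation}
The generic point of any component of $\overline{M_\infty}$ arises as such a $v$, possibly with the roles of $a$ and $a'$ exchanged. By \eqref{eqn_ruled}, the conormal vectors there are conormal to the cone $Z$. These do not fill $G^*$, so no proper component of $\overline{M_\infty}$ is nondefective.

Suppose now that $I\ne\emptyset$. Let $d'\in I$ and $d\in D\setminus\{d'\}$. If $d'-d\notin M_\infty$, then $d'-d=\lambda_1-\lambda_2$ with $\lambda_1,\lambda_2\in Y^c$ not both in $D$. If $\lambda_1\in\Omega$ and $\lambda_2\in D$, then $(d',\lambda_1)$ determines $d$. If $\lambda_1\in D$ and $\lambda_2\in\Omega$, then $(d',\lambda_2)$ leaves at most two choices for $d$. So this happens for at most $3|I||\Omega|+|\Omega|^2=o(|I|q)$ pairs $(d',d)$. Thus $M_\infty$ contains almost all of $I-D$, and $|M_\infty|\asymp|I|q$. By (A), $|I|\asymp p^i$ and $\dim\overline{M_\infty}=n+i$ for some $i<n$.

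Some component $M_1$ of dimension $n+i$ contains a positive proportion of $I-D$. So a positive proportion of $I$ lies in the definable set $\{z:z-Y\subset M_1\}$. This set has $O(p^i)$ points, again because translates of $-D$ meet at most once. Hence there is a geometrically irreducible variety $I_1$ of dimension $i$, in which $I$ has positive density, such that the difference map $I_1\times Y\to M_1$ is dominant and generically finite.

The variety $M_1$ has contact spaces of some dimension $\delta\ge1$. At a general point $z-y$, a covector is conormal to $M_1$ exactly when it is conormal both to $I_1$ at $z$ and to $Y$ at $y$. So, near a general rational triple $(z,y,\chi)$, the preimage of the contact space $\Lambda$ is a smooth product $C_1\times C_2$ of dimension $\delta$. Here $C_1\subset I_1$ and $C_2\subset Y$ are geometrically irreducible, and each lies in a translate of $\Lambda$. By averaging, we can choose the triple so that $I$ has positive density in $C_1$ and $D\cap Y^\circ$ has density $1-o(1)$ in $C_2$.

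By Lemma \ref{lem_basic}(1), a translate of $\Lambda$ contains $O(p^{\delta/2})$ points of $D$. So both $C_1$ and $C_2$ have dimension $\delta/2$. The differences from $D\cap Y^\circ\cap C_2$ then cover almost all vectors parallel to $\Lambda$. The disjoint set $I\cap C_1$ supplies $\gg p^\delta$ further such differences. This contradicts Lemma \ref{lem_basic}(1).

Hence $I$, $\Omega$ and $M$ are empty, and $M_\infty\subset N$. The last assertion follows from \eqref{eqn_ruled} with $k'=k$ and $a'=a$.
\end{proof}

In particular $Y^\circ(k)\subset D$. By (B), the uniqueness in Lemma \ref{lem_basic}(1) and the upper bound $2$ in \eqref{eqn_sec} hold for $Y^\circ(k')$, for every regular extension $k'$ of $k$.

\section{The Hessian}

On $Y^\circ$ we differentiate with respect to $x$. Put $B_y=f''(y)$, a symmetric bilinear map $V\times V\to N$. The conormal vectors at $y$ are $\chi=(-bf'(y),b)$ with $b\in N^*$, and the Hessian of $\chi$ is $bB_y$. Put $\Delta_y(b)=\det(bB_y)$.

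\begin{lemma}\label{lem_S}
There are a nonconstant squarefree form $\Delta$ on $N^*$ and a function $S$ on $N$ with the following properties.
\begin{enumerate}
\item For general $y$, the form $\Delta_y$ is a scalar multiple of $\Delta$ times a square.
\item The function $1+S$ counts the rational points in the general fibres of a cover of $N$. It takes the values $0$ and $2$, each with density $1/2+o(1)$.
\item $X(d+v)=S(v)=S(s^2v)$ for almost all $(d,v,s)\in D\times N\times\F_p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the projection from the tangent space at $y$,
\[
\pi_y(a)=f(a)-f(y)-f'(y)(x(a)-x(y)),
\]
and let $c_y(v)$ be the number of $a\in D$ with $\pi_y(a)=v$. Then $\hat c_y(b)=\hat1_D(\chi)\omega^{-\chi(y)}$, which has modulus $\sqrt q$ for all $b\ne0$. Define $S_y$ by $\hat S_y=\epsilon_0g^n\eta(\Delta_y)$. By \eqref{eqn_phase}, $c_y-1\approx S_y$ for almost all $y$. In particular $c_y(s^2v)=c_y(v)$ almost always. By (C), for general $(y,v)$ and even $j>0$, the number $c_y(v)$ equals the number of arcs $a$ of $Y^\circ$ with $\pi_y(a)=t^{-j}v$.

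By Theorem \ref{thm_proper}, such an arc satisfies $t^ja\to v$. Consider the normalization of the closure of $\{(t,t^ja):t\ne0,\ a\in Y\}$, with $j$ so divisible that the fibre $t=0$ is generically reduced. For general $v\in N$, the map $(t,t^j\pi_y(a))$ is \'etale at its points over $(0,v)$. By Hensel's lemma, $c_y(v)$ is the number of $k$-points over $(0,v)$. This number does not depend on $y$, and we denote it by $1+S(v)$.

Suppose that $S$ vanishes almost everywhere. Then for every $v\in N(k)$ and general $v'$ there is an arc $a$ of $Y^\circ$ with $\pi_y(a)=v+tv'$. By Theorem \ref{thm_proper} it has a limit in $D$. So $\pi_y:D\to N$ is surjective, hence bijective. But the nonzero vectors of $T_yY$ lie outside $N$, and so they are differences of points of $D$. This contradiction shows that $\|S\|^2\gg q$.

Therefore $\la S_y,S\ra=(1+o(1))\|S\|^2\gg q$ for almost all $y$, while $\|S_y\|^2\le q$. If the divisors of $\Delta_y$ and $\Delta_{y'}$ are not congruent modulo $2$, then $\la S_y,S_{y'}\ra=o(q)$ by (A). By Bessel's inequality, only boundedly many classes modulo $2$ occur for these $y$. So the class is constant for general $y$, which gives $\Delta$ and (1). If $\Delta$ were constant, then $S_y$ would be concentrated at the origin and $\la S_y,S\ra$ would be $o(q)$.

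By (1) and the positivity of $\la S_y,S\ra$, there is one function $S_*$ with $S_y\approx S_*$ for almost all $y$. Since $\hat X=\epsilon g^n\hat1_D$ off $N^\perp$, formula \eqref{eqn_phase} gives $X(d+v)\approx S_*(v)$. Hence $S_*$ is approximately $\pm1$-valued, with mean $o(1)$. As $S_*\approx c_y-1$, it follows that $S_*\approx S$. This proves (2) and (3).
\end{proof}

To show that $\Delta$ has no rational zero, we need a local invariant that only depends on arcs. For a morphism $\pi:T\to U$ over $k$ and $u\in U(k)$, let $\delta_u(T)$ be the trace of Frobenius at $u$ on the Verdier dual of $R\pi_!\Q_\ell$, computed over $\F_p$. It is additive with respect to stratifications of $T$.

\begin{lemma}\label{lem_local}
\begin{enumerate}
\item If no arc of $T$ has an image with limit $u$, then $\delta_u(T)=0$.
\item If $\pi$ is injective on arcs, and every arc of $U$ with limit $u$ lifts to $T$, then $\delta_u(T)=\delta_u(U)$.
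\end{enumerate}
\end{lemma}

\begin{proof}
(1) We may assume that $T$ is smooth. Embed it as a dense open subset of a smooth $\overline T$ that is proper over $U$. By hypothesis $\overline T$ has no rational point over $u$. Duality commutes with proper direct images, so the trace formula gives $\delta_u(T)=0$.

(2) Strata without rational points may be discarded, by (1) and (B). We can therefore stratify $U$ and $T$ so that the strata of $T$ are finite \'etale over geometrically irreducible strata $U'$ of $U$. Over $U'$, choose a Galois cover $\widetilde U$ splitting them, with group $\mathcal G$ of exponent $j$. By adjoining constants, we may assume that it contains the constant field extension of degree $j$.

Let $\psi$ be the permutation character of $T$ over $U'$ minus the trivial character. By Artin induction, $\psi$ is a rational combination of the permutation characters of the covers $\widetilde U/C'$, where $C'$ lies in a cyclic group $C$ on whose generators $\psi\ne0$. Suppose that such a cover has an arc whose image has limit $u$. The Frobenius element $\sigma$ of the image lies in $C'$ and satisfies $\psi(\sigma)=0$. But $\sigma$ has order $j$ on the constants, so it generates $C$, a contradiction. Hence (1) applies to all these covers.
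\end{proof}

\begin{thm}\label{thm_aniso}
The form $\Delta$ has degree $n$ and no nontrivial zero over $k$. Consequently $\Delta_y$ is a nonzero scalar multiple of $\Delta$ for general $y$.
\end{thm}

\begin{proof}
Suppose that $\Delta(b)=0$ with $0\ne b\in N^*(k)$. Then $bB_y$ has constant corank $c\ge1$ on a dense open set. Also $c<n$, because $bf$ is not affine. Take a rational point $y$ of this open set, and put $\chi=(-bf'(y),b)$. By the constant rank theorem, the critical locus of $\chi$ in the open set is smooth of dimension $c$, with nondegenerate transverse Hessian. Let $y'\ne y$ be a second rational point on its component through $y$. Then $v=y-y'$ lies in $U=\ker\chi$, and not in $N$.

Put $T=\{(a,a')\in Y^\circ\times Y^\circ:\chi(a)=\chi(a')\}$. The difference map $T\to U$ is injective on arcs off the diagonal, and we remove the diagonal from $T$. By Lemma \ref{lem_conn} and Theorem \ref{thm_proper}, each arc of $U$ with limit $v$ lifts to an arc of $T$ with limit $(y,y')$. Lemma \ref{lem_local}(2) gives $\delta_v(T)=p^{1-2n}$.

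Now compactify $T$ over $U$. By Lemma \ref{lem_local}(1), the rational points over $v$ other than $(y,y')$ contribute nothing to $\delta_v(T)$. By the Morse lemma, $T$ is \'etale locally at $(y,y')$ the zero set of a quadratic form of rank $2(n-c)$ in $2n$ variables. This cone has $p^{2n-1}\pm(p^{n+c}-p^{n+c-1})$ points. The stalk of its dualizing complex at the vertex is dual to its cohomology with compact support. Hence
\[
\delta_v(T)=p^{1-2n}\pm(p^{-n-c}-p^{1-n-c}),
\]
a contradiction. So $\Delta$ has no rational zero, and Chevalley's theorem gives $\deg\Delta\ge n$.
\end{proof}

Let $k'/k$ be regular, and let $B:V\times V\to N$ be a symmetric bilinear map over $k'$. We call $B$ {\it admissible} if $\det(bB)$ is a nonzero scalar multiple of $\Delta(b)$. By (B), $\Delta$ has no nontrivial zero over $k'$. So for admissible $B$, the map $L_u=B(u,\cdot)$ is invertible for every nonzero $u\in V(k')$.

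\begin{lemma}\label{lem_rigid}
Let $B$ be admissible over a finitely generated regular extension $k'$, and let $\partial$ be a derivation of $k'/k$. There is a unique $A\in\End(V)\otimes k'$ such that
\[
(\partial B)(u,v)=B(Au,v)+B(u,Av).
\]
\end{lemma}

\begin{proof}
We first show that the locus where $\Delta$ has multiplicity at least $c$ has codimension at least $c$. This is Fedder's argument \cite{Fe}. Over $\F_p$ we have $\sum_b\Delta(b)^{p-1}=-1$, so $\prod_i(\partial/\partial b_i)^{p-1}$ sends $\Delta^{p-1}$ to a nonzero constant. Suppose that the multiplicity along some subvariety exceeds its codimension. Then, at its generic point, $\Delta^{p-1}$ lies in the ideal generated by the $p$-th powers of the local parameters. This ideal is stable under derivations, which is a contradiction.

The form $R(u)=\det L_u$ is squarefree. Indeed, a general specialization to $k$ has no rational zero, so its radical has degree $n$ by Chevalley's theorem. Thus, at a general point $u$ of a geometric component of $R=0$, there is a unique $b\ne0$ up to scalars with $bL_u=0$. These pairs $(b,u)$ form a variety of dimension $n$. Let $W$ be the closure of its image in $N^*$, and let $c$ be the generic corank of $bB$ on $W$. Then $\operatorname{codim}W\le c$, and $\Delta$ has multiplicity at least $c$ along $W$. So $W$ is a component of the locus considered above. In particular it is defined over $\overline k$.

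For $b\in W(\overline k)$ and $u\in\ker bB$, differentiating $bB(u,u)=0$ gives $b(\partial B)(u,u)=0$. By density this holds for all our pairs. So $R$ divides $\operatorname{adj}(L_u)(\partial B)(u,u)$. The map $Au=\frac12L_u^{-1}(\partial B)(u,u)$ is therefore polynomial and homogeneous of degree one, hence linear. It is clearly the only solution.
\end{proof}

Thus the map $y\mapsto B_y$ is tangent to the orbits of $\mathrm{GL}(V)$. By Rosenlicht's theorem on rational invariants, after shrinking $Y^\circ$ {\bf all $B_y$ lie in one geometric $\mathrm{GL}(V)$-orbit}. The uniqueness in Lemma \ref{lem_rigid} shows that every admissible orbit has dimension $n^2$.

\section{The oval}

For $\hat u=(\lambda,u)\in k\oplus V$, define $F_{\hat u}:Y^\circ\to N$ by $F_{\hat u}=\lambda(f-f'x)+f'u$. We write $F_u$ for $F_{(0,u)}$. The affine tangent space at $y$ consists of the points $(u,F_{(1,u)}(y))$, and
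\begin{equation}\label{eqn_dF}
dF_{\hat u}=B(u-\lambda x,dx).
\end{equation}

\begin{lemma}\label{lem_F}
Let $k'/k$ be regular and $u\in V(k')$.
\begin{enumerate}
\item If $u\ne0$, then $F_u$ is \'etale and injective on $Y^\circ(k')$. The map $F_{(1,u)}$ takes no value more than twice on the $k'$-points where it is \'etale.
\item Let $k'$ carry a valuation that is trivial on $k$ and has residue field regular over $k$. For $y\in Y^\circ(k')$ and nonzero $u,u'\in V(k')$, the matrix $L_{u'}L_u^{-1}$ formed from $B_y$ is a scalar times a matrix invertible over the valuation ring.
\item For general $u\in V(k)$, the equation $F_{(1,u)}=t^{-2}v$ has no solution in $Y^\circ(K)$ for a positive proportion of $v\in N(k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The map $F_u$ is \'etale by \eqref{eqn_dF}. Over $k'((s))$, let $y^+$ be the point near $y$ with $x(y^+)=x(y)+su$. The map $y\mapsto(f(y^+)-f(y))/s$ reduces to $F_u$. By Hensel's lemma, two points with the same value of $F_u$ would give two pairs with the same difference.

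For $F_{(1,u)}$, take $x(y^+)=x(y)+s(u-x(y))$ instead. Each \'etale solution of $F_{(1,u)}=v$ then gives a representation $(u,v)=s^{-1}y^++(1-s^{-1})y$, and there are at most two of these.

(2) For nonzero $b_1,b_2\in N^*(k')$, put $c_i=b_iL_{u'}L_u^{-1}$. Then $u'=(b_iB_y)^{-1}(c_iB_y)u$, so
\[
(c_2B_y)^{-1}(b_2B_y)(b_1B_y)^{-1}(c_1B_y)
\]
has the eigenvalue $1$. Its characteristic polynomial is unchanged if we replace $y$ by a point $y_0\in Y^\circ(k)$, since $B_y$ and $B_{y_0}$ lie in one orbit. For a primitive integral vector $b$, the matrix $bB_{y_0}$ is invertible over the valuation ring, because $\Delta$ has no zero over the residue field. It follows that $|c_1|/|b_1|=|c_2|/|b_2|$, which is (2).

(3) By the proof of (1), together with \eqref{eqn_sec} and (C), a general $z\in G(k)$ lies on at most $1+\eta(-1)^nX(z)$ tangent spaces. By Lemma \ref{lem_S} and (C), a general point $d+v$ lies on at most $1+\eta(-1)^nS(v)$ of them, and this remains true for arcs. Take $x(d)=u$ and replace $v$ by $t^{-2}v-f(d)$. For general $v\in N(k)$ this does not change the value of $S$, and $S$ takes both signs.
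\end{proof}

Put $\KK=k(Y)$. By a {\it divisor} we mean a divisorial valuation of $\KK/k$ whose residue field is regular over $k$. We call it {\it round} for a dominant map $F$ to $N$, with {\it value} $c\in N(k)$, if it lies over the exceptional divisor of the blowup of $c$. We call it round with value $\infty$ if it lies over the hyperplane at infinity.

A divisor with uniformizer $\pi$ is round for $F$ if and only if, for some $a$, the components of $\pi^{-a}dF$ form a basis of the logarithmic differentials. Indeed, in that case $a\ne0$, since exact forms have no residue. If $a<0$ the value is $\infty$. If $a>0$ then $F$ is constant on the divisor, and this constant is the value. The converse holds because we are in characteristic zero. By \eqref{eqn_dF} and Lemma \ref{lem_F}(2), all the maps $F_{\hat u}$ with $\hat u\ne0$ therefore have the same round divisors.

For general $v\in N(k)$, the arcs with $F=c+tv$ come from the round divisors with value $c$. By Hensel's lemma and (A), each of these divisors contributes one arc on average over $v$. The same holds for $F=t^{-2}v$ and the value $\infty$. Lemma \ref{lem_F}(1) thus gives the following.
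\begin{itemize}
\item[(R)] For $u\ne0$, the values of $F_u$ give a bijection from the round divisors to $N(k)\cup\{\infty\}$. The map $F_{(1,u)}$ takes no value on more than two round divisors.
\end{itemize}
The round divisor on which $F_u$ is infinite does not depend on $u\ne0$, since otherwise some $F_{u+u'}$ would be infinite on two. We denote it by $E$.

Filter $k\oplus V$ by the order of the pole of $dF_{\hat u}$ along $E$, as a logarithmic form. Choose a basis $e_0,\dots,e_n$ adapted to this filtration, with $e_1,\dots,e_n\in V$. After translating $x$, we may take $e_0=(1,0)$. Write $F_i=F_{e_i}$, and let $\alpha_i$ be the corresponding order. We have $\alpha_i>0$ for $i\ge1$. Also $\alpha_0\ge\alpha_i$ for all $i$. For otherwise $F_{(1,u)}$ would have the same leading term as $F_u$ for general $u$, and $F_{(1,u)}=t^{-2}v$ would be solvable for general $v$, contrary to Lemma \ref{lem_F}(3).

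We now degenerate to the normal cone of $E$. Substitute $\pi=t/\tau$ for a uniformizer of $E$. This embeds $\KK(t)$ in $\KK_0((t))$, where $\KK_0=k(E)(\tau)$. Let $\bar F_i$ be the reduction of $t^{\alpha_i}F_i$ modulo $t$. It is homogeneous of degree $\alpha_i$ in $\tau$.

For $\hat u=\sum u_ie_i$, the map $\bar F_{\hat u}=\sum u_i\bar F_i$ is the reduction of the map $F$ with parameter $\sum u_it^{\alpha_i}e_i$. It is nonconstant for $\hat u\ne0$, because the basis is adapted. Since $\bar F_1$ is dominant, Lemma \ref{lem_F}(2) shows that all these maps are dominant. Applied to composite valuations, it also shows that they have the same round divisors in $\KK_0$. By Hensel's lemma, the bounds of Lemma \ref{lem_F}(1) hold for them on dense open subsets of a model of $\KK_0$. Hence (R) holds for the maps $\bar F_{\hat u}$.

\begin{lemma}\label{lem_oval}
We have $\alpha_0=2\alpha_i$ for $1\le i\le n$.
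\end{lemma}

\begin{proof}
The group $k^*$ acts on $\KK_0$ by scaling $\tau$. The round divisors on which $\bar F_1$ is $0$ and $\infty$ are $\tau=0$ and $\tau=\infty$, and all the others have infinite orbits. So by (R), $\bar F_0$ is finite on each of the $q$ round divisors $C$ other than $\tau=\infty$. For these, put
\[
\ell_C=\{(u,\bar F_0(C)+\bar F_u(C)):u\in V\}.
\]
This family is definable, by quantifier elimination for henselian fields \cite{Pas}, so we may view it over $\F_p$.

By (R), the directions of the $\ell_C$, together with $N$, form a spread of $G$. In the resulting translation plane of order $q$, the $\ell_C$ are lines with distinct directions, and no three of them are concurrent. With the line at infinity they form a dual oval. Since $q$ is odd, Qvist's theorem \cite{Qv} shows that the points lying on exactly one of these $q+1$ lines form an oval. Its point at infinity is the direction $N$. Hence its affine part is the graph of a function $f_0:V\to N$, and no three points of this graph lie on an $\F_p$-line.

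The oval is invariant under the action of $k^*$. With $w_i=\alpha_0-\alpha_i$, this gives $f_0(s^{w_i}\lambda e_i)=s^{\alpha_0}f_0(\lambda e_i)$. If $w_i=0$ or $f_0(e_i)=0$, then the graph contains many collinear points. Otherwise it contains the points $(s^{w_i}e_i,s^{\alpha_0}f_0(e_i))$. The same construction with $\tau$ replaced by any root of $\tau$ would give other models, so we argue directly with these points. They lie on a plane curve of degree $\alpha_0/h\ge2$, where $h=\gcd(\alpha_0,\alpha_i)$. The map $s\mapsto s^h$ is injective on $k^*$, since $\bar F_i$ is generically injective and homogeneous of degree $\alpha_i$. So they are almost all the rational points of this curve. A geometrically irreducible plane curve of degree at least three has a Zariski dense set of rational collinear triples, by uniform position and (A). Hence $\alpha_0/h=2$. Since $0<\alpha_i<\alpha_0$, the lemma follows.
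\end{proof}

\section{Proof of the main result}

Write $\alpha=\alpha_1$, and regard $B=f''$ as a bilinear map over $\KK$.

\begin{lemma}\label{lem_limit}
The function $t^\alpha x$ is integral, and its reduction $\xi$ is a transcendence basis of $\KK_0$. The map $B$ is regular along $E$. Its reduction $\bar B$ is admissible and has coefficients in $k$.
\end{lemma}

\begin{proof}
Let $\cR$ be the space of $\hat u=\sum u_ie_i$, with $u_i\in\KK_0$, such that $\sum u_i\,d\bar F_i=0$. It contains no nonzero constant vector. So no nonzero subspace of $\cR$ is stable under all derivations.

Let $\hat u\in\cR$, and let $z$ be a general rational point of a model of $\KK_0$. The differential of $\bar F_{\hat u(z)}$ vanishes at $z$, and its Hessian there is $-\sum du_i\otimes d\bar F_i$. This Hessian is nonzero if some derivative of $\hat u$ lies outside $\cR$. It is then a dominant quadratic map, because the blowup of $z$ is round. Since a quadratic map is even, $\bar F_{\hat u(z)}$ is then not generically injective. It follows that $\cR\cap(V\otimes\KK_0)=0$.

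By \eqref{eqn_dF} we have $dF_0+\sum x_i\,dF_i=0$. We rescale this relation using Lemma \ref{lem_oval} and reduce it modulo $t$. This shows that $t^\alpha x$ is integral and that $\cR$ is spanned by $(1,\xi)$. The Hessian $-\sum d\xi_i\otimes d\bar F_i$ is dominant, so the $d\xi_i$ are independent.

Hence $B=\partial(t^\alpha f')/\partial(t^\alpha x)$ is integral, and $\bar B(u,d\xi)=\sum_{i\ge1}u_i\,d\bar F_i$. For $0\ne u\in V\otimes\KK_0$ this is nonzero, and so it is invertible by Lemma \ref{lem_F}(2). Therefore $\det(b\bar B)$ is not identically zero, and $\bar B$ is admissible.

For $v\in V$, let $\partial_v$ be the corresponding derivation in the coordinates $\xi$, and let $A_v$ be the endomorphism given by Lemma \ref{lem_rigid} for $\bar B$. The tensor $(\partial_v\bar B)(u,u')$ is symmetric in $u,u',v$, and $\bar B$ is homogeneous of degree zero. So Euler's identity gives
\[
0=(\partial_v\bar B)(\xi,u)=\bar B(A_v\xi,u)+\bar B(\xi,A_vu)\quad\text{for all }u.
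\]
Taking $u=\xi$ gives $A_v\xi=0$, and then $A_vu=0$ for all $u$. Thus $\bar B$ is constant.
\end{proof}

The next lemma uses the classical criterion for a linear differential system to be of finite type \cite{GQS}.

\begin{lemma}\label{lem_field}
Suppose that $B\ne\bar B$. Then there are an extension $k_1/k$ of degree $n$ and a $k$-linear bijection $\sigma:N\to k_1$ such that $\sigma B$ has rank one, where $\sigma$ is viewed as an element of $N^*\otimes k_1$.
\end{lemma}

\begin{proof}
Write $B=\bar B+t^\delta B_1+\cdots$ with $\delta>0$ and $B_1\ne0$. Then $B_1$ is homogeneous of negative degree in $\xi$. Let $\ft$ be the space of bilinear maps $\bar B(Au,v)+\bar B(u,Av)$, with $A\in\End V$. Taking leading terms in Lemma \ref{lem_rigid} shows that the first derivatives of $B_1$ take values in $\ft$. Moreover, the derivatives of $B_1$ of each order are totally symmetric tensors. So the derivative of order $j\ge1$ is a linear form on the part of degree $j+2$ of the graded module
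\[
(\operatorname{Sym}V\otimes N^*)/(\operatorname{Sym}V\cdot\ft^\perp).
\]
Since $B_1$ is not a polynomial, this module does not have finite length. By the Nullstellensatz there are, over $\overline k$, nonzero $\lambda\in V^*$ and $\nu\in N$, and an endomorphism $A$, such that $\bar B(u,Au)=\lambda(u)^2\nu$.

Thus $Au=\lambda(u)^2L_u^{-1}\nu$. As $\det L_u$ is squarefree, $\lambda$ divides $A$, say $Au=\lambda(u)e$. Then $\bar B(e,u)=\lambda(u)\nu$. So the rank one map $A$ lies in $k_1\otimes\overline k$, where
\[
k_1=\{a\in\End_kV:\ \bar B(au,v)=\bar B(u,av)\text{ for all }u,v\}.
\]
The elements of $k_1$ commute with $(b\bar B)^{-1}(b'\bar B)$. For general $b,b'$ this map has distinct eigenvalues, since $\Delta$ is squarefree. Hence $k_1$ is a commutative algebra. It is a field, because $\bar B$ has no zero divisors. The existence of a rank one element forces $\dim_{k_1}V=1$.

Identify $V$ with $k_1$, so that $\bar B(u,v)=\bar B(1,uv)$. Let $\sigma$ be the inverse of $\bar B(1,\cdot)$. Then $\sigma\bar B$ has rank one. Finally, $\bar B$ lies in the closure of the orbit of $B$, and both orbits have dimension $n^2$. So they coincide, and $\sigma B$ has rank one as well.
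\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
We show that $B$ is constant. Suppose not, and take $k_1$ and $\sigma$ from Lemma \ref{lem_field}. By \eqref{eqn_dF}, the functions $\sigma F_{\hat u}\in k_1(Y)$ have proportional differentials. Put $r=\sigma F_1$. For each $\hat u$, the image of $(r,\sigma F_{\hat u})$ is then a geometrically irreducible plane curve over $k_1$. The set $Y^\circ(k)$ maps injectively to its $k_1$-points. By (A), it covers almost all of them.

Let $u\in V$, and suppose that the curve $(r,\sigma F_u)$ is not a line. For general $s\in k$, the function $\sigma F_u+sr$ on this curve has a fibre whose only ramification is one simple point. So its geometric monodromy group contains a transposition. The ordered pairs that form transpositions in this group make up a single orbit, which is stable under Frobenius. By (A), the function takes a positive proportion of its values more than once on $k_1$-points. This contradicts the injectivity of $F_{u+se_1}$. Therefore
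\[
\sigma F_u=\lambda(u)r+\mu(u),
\]
with $k$-linear maps $\lambda,\mu:V\to k_1$. Here $\lambda$ is bijective, since $F_u$ is nonconstant for $u\ne0$.

By Lemma \ref{lem_F}(1), a general $k_1$-line now meets the curve $(r,\sigma F_0)$ in at most two $k_1$-points. So this curve has degree at most two. The function $r$ is generically injective on its rational points, and hence has degree one on it. Thus $\sigma F_0$ is a rational function of $r$ of degree at most two. By Lemma \ref{lem_oval} it has a double pole at $r=\infty$, so $\sigma F_0=ar^2+br+c$ with $a\ne0$. The identity $dF_0+\sum x_i\,dF_i=0$ becomes
\[
2ar+b+\lambda(x)=0.
\]
So $r$, and with it every $\sigma F_u$, is an affine function of $x$. The conjugates of $\sigma$ span $N^*\otimes k_1$. Hence $f'$ is affine and $B$ is constant after all.

It follows that $Y$ is the graph of a polynomial map $V\to N$ of degree at most two. Since $D\subset Y$, our planar functions are quadratic for a set of primes belonging to the ultrafilter. This contradicts their choice.
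\end{proof}

\begin{thebibliography}{99}

\bibitem{BB} C. Beierle and T. Beyne, A degree bound for planar functions, {\it Comb. Theory} 5(3) (2025), \#17.

\bibitem{BBD} A. Beilinson, J. Bernstein and P. Deligne, Faisceaux pervers, {\it Ast\'erisque} 100 (1982).

\bibitem{BCV} E. Bergman, R. S. Coulter and I. Villa, Classifying planar monomials over fields of order a prime cubed, {\it Finite Fields Appl.} 78 (2022).

\bibitem{CSZ} F. Caullery, K.-U. Schmidt and Y. Zhou, Exceptional planar polynomials, {\it Des. Codes Cryptogr.} 78 (2016).

\bibitem{CP} M. Chardin and P. Philippon, R\'egularit\'e et interpolation, {\it J. Algebraic Geom.} 8 (1999).

\bibitem{CDM} Z. Chatzidakis, L. van den Dries and A. Macintyre, Definable sets over finite fields, {\it J. Reine Angew. Math.} 427 (1992).

\bibitem{C} R. S. Coulter, The classification of planar monomials over fields of prime square order, {\it Proc. Amer. Math. Soc.} 134 (2006).

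\bibitem{CH} R. S. Coulter and M. Henderson, Commutative presemifields and semifields, {\it Adv. Math.} 217 (2008).

\bibitem{CL} R. S. Coulter and F. Lazebnik, On the classification of planar monomials over fields of square order, {\it Finite Fields Appl.} 18 (2012).

\bibitem{CM} R. S. Coulter and R. W. Matthews, Planar functions and planes of Lenz--Barlotti class II, {\it Des. Codes Cryptogr.} 10 (1997).

\bibitem{De} P. Deligne, La conjecture de Weil II, {\it Publ. Math. IH\'ES} 52 (1980).

\bibitem{SGA} P. Deligne and N. Katz, {\it Groupes de monodromie en g\'eom\'etrie alg\'ebrique} (SGA 7 II), Lecture Notes in Math. 340, Springer, 1973.

\bibitem{DO} P. Dembowski and T. G. Ostrom, Planes of order $n$ with collineation groups of order $n^2$, {\it Math. Z.} 103 (1968).

\bibitem{Fe} R. Fedder, $F$-purity and rational singularity, {\it Trans. Amer. Math. Soc.} 278 (1983).

\bibitem{Feng} T. Feng, On homogeneous planar functions, arXiv preprint, December 2013.

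\bibitem{Gl} D. Gluck, A note on permutation polynomials and finite geometries, {\it Discrete Math.} 80 (1990).

\bibitem{GQS} V. Guillemin, D. Quillen and S. Sternberg, The classification of the irreducible complex algebras of infinite type, {\it J. Analyse Math.} 18 (1967).

\bibitem{GTZ} R. M. Guralnick, T. J. Tucker and M. E. Zieve, Exceptional covers and bijections on rational points, {\it Int. Math. Res. Not.} (2007).

\bibitem{Hi} Y. Hiramine, A conjecture on affine planes of prime order, {\it J. Combin. Theory Ser. A} 52 (1989).

\bibitem{Hou} X.-D. Hou, $p$-ary and $q$-ary versions of certain results about bent functions and resilient functions, {\it Finite Fields Appl.} 10 (2004).

\bibitem{La} G. Laumon, Transformation de Fourier, constantes d'\'equations fonctionnelles et conjecture de Weil, {\it Publ. Math. IH\'ES} 65 (1987).

\bibitem{Pas} J. Pas, Uniform $p$-adic cell decomposition and local zeta functions, {\it J. Reine Angew. Math.} 399 (1989).

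\bibitem{Qv} B. Qvist, Some remarks concerning curves of the second degree in a finite plane, {\it Ann. Acad. Sci. Fennicae Ser. A I} 134 (1952).

\bibitem{RG} M. Raynaud and L. Gruson, Crit\`eres de platitude et de projectivit\'e, {\it Invent. Math.} 13 (1971).

\bibitem{RS} L. R\'onyai and T. Sz\H{o}nyi, Planar functions over finite fields, {\it Combinatorica} 9 (1989).

\bibitem{QST} W. Sawin, with A. Forey, J. Fres\'an and E. Kowalski, Quantitative sheaf theory, {\it J. Amer. Math. Soc.} 36 (2023).

\bibitem{SS} G. Scheja and U. Storch, \"Uber Spurfunktionen bei vollst\"andigen Durchschnitten, {\it J. Reine Angew. Math.} 278/279 (1975).

\bibitem{SV} K.-O. St\"ohr and J. F. Voloch, Weierstrass points and curves over finite fields, {\it Proc. London Math. Soc.} 52 (1986).

\bibitem{Z} M. E. Zieve, Planar functions and perfect nonlinear monomials over finite fields, {\it Des. Codes Cryptogr.} 75 (2015).

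\end{thebibliography}

\end{document}
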